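\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Optimal spatial regularity of fast $p$-Laplacian flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal spatial regularity of the evolution $p$-Laplacian equation in the plane for all $1<p<2$. Every weak solution has H\"older continuous second space derivatives, and it belongs to the Iwaniec--Manfredi class, endpoint included. In any dimension the optimal exponent is shown to be that of the stationary equation.
\end{abstract}

\maketitle

\section{Introduction}

The porous medium equation (PME), $u_t=\Delta(u^m/m)$, and the $p$-Laplacian equation (PLE),
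\begin{equation}\label{ple}
u_t=\Delta_pu:=\dv(|\nabla u|^{p-2}\nabla u),
\end{equation}
are the basic models of nonlinear diffusion. S\'anchez and V\'azquez \cite{SV} identified their radial selfsimilar solutions when $p=m+1$, with the purpose of carrying the theory of the PME over to the PLE; see also \cite{ISV}. In the fast range, $m<1$ and $p<2$, the two theories are far apart on a basic question. Continuous positive solutions of the PME are smooth, whereas the PLE is singular at every critical point of $u(\cdot,t)$. How smooth are its solutions?

The radial solution $u=n(p')^{p-1}t+|x|^{p'}$, $p'=p/(p-1)$, suggests the class $C^{p'}$. This is the right answer for $p>2$, by the bound on $u_t$ in \cite{LLYZ} and the elliptic results \cite{ATU,LO}. For $p<2$ it is wrong, because of nonradial saddle points. In the plane there are $p$-harmonic functions which are homogeneous of degree $1+\alpha$, cf.\ \cite{Ar}, where
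\begin{equation}\label{alpha}
\alpha=\frac{p+\sqrt{p^2+12(p-1)}}{6(p-1)},\qquad 1<\alpha<\frac1{p-1}.
\end{equation}
Iwaniec and Manfredi \cite{IM} proved that $1+\alpha$ is the exact order of smoothness of planar $p$-harmonic functions. Uniform estimates of every smaller order were obtained recently in \cite{MSTU}.

Much less has been proved for the evolution equation. The gradient is H\"older continuous \cite{DF,DiB}, and there are second order Sobolev estimates \cite{FPS}. A Lipschitz estimate in time appears in \cite{T}. Combined with \cite{LL}, it gives $u(\cdot,t)\in C^{1,\gamma}$ for all $\gamma<1$ in the plane. To our knowledge, no pointwise bound for $D^2u$ has been obtained for general solutions in any dimension $n\ge2$.

We assume $1<p<2$ throughout and write $Q_r=B_r\times(-r^2,r^2)$. The symbols $\nabla$ and $D^j$ refer to the space variables. Our main result is the following.

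\begin{theorem}\label{main}
Let $n=2$ and write $1+\alpha=k+\gamma$, with $k$ an integer and $0<\gamma\le1$. If $u$ is a weak solution of \eqref{ple} in $Q_4$ and $|u|\le M$, then
\begin{equation}\label{holder}
\sup_{|t|<1}\|u(\cdot,t)\|_{C^{k,\gamma}(B_1)}\le C(p,M).
\end{equation}
The derivatives $D^ju$, $1\le j\le k$, are H\"older continuous in $(x,t)$ in $Q_1$ and vanish where $\nabla u=0$. At the other points of $Q_1$,
\begin{equation}\label{point}
|D^ju|\le C(j,p,M)\,|\nabla u|^{1-(j-1)/\alpha}\qquad\text{for all }j\ge1.
\end{equation}
The exponent $\alpha$ cannot be increased.
\end{theorem}

Planar weak solutions are locally bounded \cite{DiB}, so the theorem applies locally to all of them. We always have $k\ge2$. Moreover, $k\ge3$ for $p<13/10$, and $k\to\infty$ as $p\to1$.

In dimension $n\ge2$, let $\alpha_n$ be the infimum of the numbers $a>0$ for which there is a non-affine $p$-harmonic function in $\RR^n$ with $|\nabla U|\le C(1+|x|)^a$. Adding dummy variables shows that $\alpha_n\le\alpha$. The next result says that the evolution loses no spatial regularity with respect to the stationary equation, except possibly at the endpoint.

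\begin{theorem}\label{alldim}
In dimension $n$, the regularity assertions of Theorem \ref{main} hold with $\alpha$ replaced by any $a\in(0,\alpha_n)$, with constants depending also on $n$ and $a$. Estimate \eqref{point} fails for $a>\alpha_n$. In particular, bounded weak solutions have H\"older continuous second space derivatives if $n=3$ and $4/3\le p<2$, or if $n=4$ and $200/101\le p<2$.
\end{theorem}

The last sentence uses the elliptic estimates of Behn, Diening and Nowak \cite{BDN}. No other proof below depends on a recent preprint. We do not determine $\alpha_n$ for $n\ge3$, and we make no claim about the continuity of $u_t$.

The proof has three parts. In Section \ref{time} we show that the flow is almost stationary at the scales that matter. In Section \ref{plane} we introduce variables in which a planar time slice satisfies an inhomogeneous Cauchy--Riemann system. They give the decay of $\nabla u$ at a critical point with no loss in the exponent. Section \ref{reg} combines these facts. As an application, Section \ref{app} classifies the local behaviour at critical points in terms of selfsimilar solutions.

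\section{Analysis in the time variable}\label{time}

Here the dimension is arbitrary and $u$ is a weak solution in $Q_4$ with $|u|\le M$. We put $\mu=p-1$ and $\rho=|\nabla u|$. Constants may depend on $n,p,M$ and on the exponents being used, but not otherwise on $u$. We need two classical facts.

\smallskip
\noindent (F1) A bounded weak solution is continuous, and its gradient is locally bounded and locally H\"older continuous in $(x,t)$, with bounds that depend on the solution only through its supremum norm. See \cite{DF,DiB}, or \cite{IJS} together with \cite{JLM}. Thus there are $G\ge1$ and $\theta\in(0,1)$ such that, in $Q_3$,
\begin{equation}\label{F1}
\rho\le G,\qquad |\nabla u(x,t)-\nabla u(y,s)|\le G(|x-y|+|t-s|)^\theta .
\end{equation}

\noindent (F2) If the gradient of a bounded solution stays within distance $1/2$ of a unit vector in a cylinder, then the solution is smooth there, with interior bounds for all derivatives. This follows from (F1) and the Schauder theory \cite{LSU}.

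\smallskip
The following estimate is weaker than the Lipschitz bound of \cite{T}, but it is all we need and it has a short proof. The idea of comparing different time increments in $L^m$ comes from that paper.

\begin{proposition}\label{almost}
For every $\eps\in(0,1)$ we have $|u(x,t)-u(x,s)|\le C_\eps|t-s|^{1-\eps}$ in $Q_2$.
\end{proposition}

\begin{proof}
Put $A(\xi)=|\xi|^{p-2}\xi$ and $V(\xi)=|\xi|^{(p-2)/2}\xi$. We use the standard relations
\begin{gather*}
|A(\xi)-A(\eta)|\le C(|\xi|+|\eta|)^{p-2}|\xi-\eta|,\qquad
|A(\xi)-A(\eta)|^{p'}\le C|V(\xi)-V(\eta)|^2,\\
(A(\xi)-A(\eta))\cdot(\xi-\eta)\simeq|V(\xi)-V(\eta)|^2\simeq(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2 .
\end{gather*}
Given finitely many pairs $(u_i,\xi_i)\in\RR\times\RR^n$, let $[u],[\xi],[A],[V]$ be the diameters of the sets $\{u_i\}$, $\{\xi_i\}$, $\{A(\xi_i)\}$, $\{V(\xi_i)\}$. For $m\ge2$ we have
\begin{equation}\label{diam}
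[A][\xi]\le C[V]^2,\qquad
[V]^2[u]^{m-2}\le C\sum_{i,j}|V(\xi_i)-V(\xi_j)|^2|u_i-u_j|^{m-2}.
\end{equation}
Indeed, let $R=\max|\xi_i|$. Comparing every vector with the longest one gives $[A]\le CR^{p-2}[\xi]$, while $[V]^2\ge cR^{p-2}[\xi]^2$. For the second inequality take $i,j$ with $|u_i-u_j|=[u]$. If $|V(\xi_i)-V(\xi_j)|\ge[V]/4$ we are done. Otherwise some $V(\xi_l)$ is at distance at least $[V]/4$ from both $V(\xi_i)$ and $V(\xi_j)$, and $u_l$ is at distance at least $[u]/2$ from one of $u_i,u_j$.

Let $d_h(x,t)=u(x,t+h)-u(x,t)$. We claim that for $q=p+j(2-p)$, $j=0,1,\dots$, for every $r<3$ and all small $h>0$,
\begin{equation}\label{ind}
\iint_{Q_r}|d_h|^q\le Ch^{q-p}.
\end{equation}
This is trivial for $q=p$. Assume it for $q$, and let $m=q+2-p\ge2$.

We have $\partial_td_h=\dv F_h$, where $F_h=A(\nabla u(t+h))-A(\nabla u(t))$. Test this equation with $\chi^p|d_h|^{m-2}d_h$, where $\chi$ is a cutoff in $(x,t)$, and use
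$\chi^{p-1}|F_h||d_h|\le\sigma\chi^p|F_h|^{p'}+C_\sigma|d_h|^p$ with $\sigma$ small. Since $m-2+p=q$ and $|d_h|^m\le C|d_h|^q$, we get for every $r<3$
\begin{equation}\label{energy}
\sup_{|t|<r^2}\int_{B_r}|d_h|^m+\iint_{Q_r}|V(\nabla u(t+h))-V(\nabla u(t))|^2|d_h|^{m-2}\le Ch^{q-p}.
\end{equation}

The second difference $z=d_{2h}-2d_h$ satisfies $z(t)=\int_0^h\dv F_h(t+\tau)\,d\tau$. Testing with $\eta|z|^{m-2}z$, where $\eta$ is a cutoff in $x$, gives
\[
\int\eta|z|^m\,dx\le C\int_0^h\!\!\int_{\operatorname{supp}\eta}|F_h(t+\tau)|\big(|\nabla z|+|z|\big)|z|^{m-2}\,dx\,d\tau .
\]
Consider the values of $(u,\nabla u)$ at the point $x$ and at the five times $t$, $t+h$, $t+2h$, $t+\tau$, $t+\tau+h$. By Young's inequality and \eqref{diam}, the integrand is at most
\[
C\big([A][\xi]+[A]^{p'}+[u]^p\big)[u]^{m-2}\le C[V]^2[u]^{m-2}+C[u]^q.
\]
Any two of these times differ by at most $2h$. We integrate in $t$ and apply the second inequality of \eqref{diam}, followed by \eqref{energy} and \eqref{ind} in a slightly larger cylinder. The result is
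\[
\iint_{Q_r}|z|^m\le Ch^{1+q-p}\le Ch^{m-p}.
\]
Hence $\|d_h\|\le\frac12\|d_{2h}\|+Ch^{1-p/m}$ in the norm of $L^m(Q_r)$. We iterate until the increment has a fixed size. Since $1-p/m<1$, the resulting geometric series converges and $\|d_h\|\le Ch^{1-p/m}$. This is \eqref{ind} with $m$ in place of $q$.

Finally, $d_h$ is bounded and uniformly Lipschitz in $x$, so the first term of \eqref{energy} yields $|d_h|^{m+n}\le Ch^{q-p}$ in $Q_2$. The ratio $(q-p)/(m+n)$ tends to $1$ as $j\to\infty$.
\end{proof}

\noindent{\bf Rescaling.} Fix $r_0\le1/4$ with $r_0^2G^{2-p}\le1$, and let $0<a<1/\mu$. For
\begin{equation}\label{range}
(x_0,t_0)\in Q_{3/2},\qquad 0<r\le r_0,\qquad r^a\le R\le G,
\end{equation}
the function
\[
\tilde u(y,s)=\frac{u(x_0+ry,\,t_0+r^2R^{2-p}s)-u(x_0,t_0)}{rR}
\]
is again a solution of \eqref{ple}. For $|s|\le1$ and $|y|\le1/(2r)$, Proposition \ref{almost} gives
\begin{equation}\label{frozen}
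|\tilde u(y,s)-\tilde u(y,0)|\le C_\eps\, r^{1-2\eps}R^{-\mu-(2-p)\eps}\le Cr^{(1-a\mu)/2},
\end{equation}
if $\eps$ is chosen small enough.

\begin{lemma}\label{scale}
Assume \eqref{range}.

\noindent{\rm(i)} If $R=\rho(x_0,t_0)$ and $\rho(\cdot,t_0)\le2R$ in $B_r(x_0)$, then $\tilde u$ is smooth in a cylinder $Q_c$ of fixed size, with uniform bounds for each derivative.

\noindent{\rm(ii)} Let $\tilde u_i$ be such rescalings of solutions bounded by $M$, with $r_i\to0$. Suppose that $|\nabla\tilde u_i(y,0)|\le C(1+|y|)^a$ for $|y|\le L_i$, where $L_i\to\infty$. Then a subsequence of $\tilde u_i(\cdot,0)$ converges in $C^1_{\rm loc}(\RR^n)$ to a $p$-harmonic function.
\end{lemma}

\begin{proof}
In (i), $\tilde u$ is uniformly bounded in $Q_1$ by \eqref{frozen}, and $|\nabla\tilde u(0,0)|=1$. Apply (F1) and then (F2). In (ii), the functions are locally uniformly bounded in $\RR^n\times(-1,1)$. By (F1) and \eqref{frozen}, a subsequence converges locally uniformly, together with the gradients, to a solution that does not depend on $s$.
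\end{proof}

By \eqref{F1}, part (i) applies at every point where $R=\rho>0$, with $a=\theta$ and $r=cR^{1/\theta}$. So $u$ is smooth near that point, and $|u_{tt}(x_0,t)|\le CR^{-b}$ for $|t-t_0|\le cR^b$, with a fixed exponent $b$. Taylor's formula with increment $h=cR^b$ and Proposition \ref{almost} give $|u_t(x_0,t_0)|\le C_\eps h^{-\eps}+C$. Renaming $\eps$, we obtain for every $\eps>0$
\begin{equation}\label{ut}
|\Delta_pu|=|u_t|\le C_\eps\,\rho^{-\eps}\qquad\text{in }Q_{3/2}\cap\{\rho>0\}.
\end{equation}

\section{Analysis at a critical point in the plane}\label{plane}

We now study one time slice. In this section $v\in C^1(\overline B_1)$, $B_1\subset\RR^2$, and $\rho=|\nabla v|$. We assume that $v$ is smooth in $\mathcal O=\{x\in B_1:\rho>0\}$ and that
\begin{equation}\label{hyp}
\rho\le K|x|^\theta\ \text{ in }B_1,\qquad |\Delta_pv|\le K\rho^{-\eps}\ \text{ in }\mathcal O .
\end{equation}
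No equation is imposed on the critical set. We suppose that $\bar a\ge\alpha$ is a number with $\delta:=1-\bar a(\mu+\eps)>0$. Define
\[
S(r)=\max_{|x|=r}\rho,\qquad a_*=\sup\big\{a>0:\ \liminf_{r\to0}r^{-a}S(r)=0\big\}\ \ge\theta,
\]
and
\begin{equation}\label{ell}
\ell(a)=\Big(1+\frac1a\Big)^{1/2}\Big(1+\frac1{\mu a}\Big)^{1/2}.
\end{equation}
The function $\ell$ is decreasing, $\ell(\alpha)=2$, and $\ell(1/\mu)=\sqrt{2p}>4/3$.

\begin{proposition}\label{schwarz}
We have $\rho\le C|x|^{\min\{a_*,\bar a\}}$ in $B_1$, where $C$ depends only on $p,K,\theta,\eps,\bar a$. If $a_*<\bar a$, then $\ell(a_*)$ is $2$ or $3/2$. In particular,
\begin{equation}\label{decay}
|\nabla v(x)|\le C|x|^\alpha\qquad\text{in }B_1.
\end{equation}
\end{proposition}

The proof occupies the rest of the section.

\medskip
\noindent{\bf New variables.} In $\mathcal O$ we write $\nabla v=\rho\nu$ and set
\[
\nu=(\cos\phi,\sin\phi),\quad e=(-\sin\phi,\cos\phi),\quad f=\log\rho,\quad X=x\cdot\nu,\quad Y=x\cdot e .
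\]
The angle $\phi$ is defined only locally, but $d\phi$ is a closed form on $\mathcal O$. We identify vectors with $1$-forms, and $2$-forms with functions. The symmetry of $D^2v$ and the formula $\Delta_pv=\dv(\rho^\mu\nu)$ give
\begin{equation}\label{CR}
df(e)=d\phi(\nu),\qquad \mu\,df(\nu)+d\phi(e)=g,\qquad g:=\rho^{-\mu}\Delta_pv .
\end{equation}
For $a\in[\theta/2,\bar a]$ put $\lambda=1+1/a$ and $\ell=\ell(a)$, and define
\[
\zeta=\frac X\lambda-i\,\frac Y\ell,\qquad W=\frac{\rho^{1/a}\exp(i\ell\phi)}{\zeta},\qquad
\Omega=\frac{dW}W=dP+i\omega .
\]
Although $W$ may be multivalued, the function $P=f/a-\log|\zeta|$ and the closed form $\omega=\ell\,d\phi-d\arg\zeta$ are well defined in $\mathcal O$. Since $|\zeta|\simeq|x|$,
\begin{equation}\label{Pg}
\exp P\simeq\rho^{1/a}/|x|,\qquad |g|\le C\max\{1,\exp(-P)\}\,|x|^{\delta-1}.
\end{equation}
We put $P=-\infty$ at the critical points other than $0$, so that $\exp P$ is continuous in $\overline B_1\setminus\{0\}$.

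The function $W$ is chosen to be constant on the local $p$-harmonic functions whose Legendre transform is $\rho^\lambda\cos\ell\phi$. These belong to the classical hodograph theory \cite{Ar,IM}. Expressing a general solution through two particular ones is the idea of Bers' generating pairs \cite{Be}.

We have $dX=\nu+Y\,d\phi$ and $dY=e-X\,d\phi$. Using $\lambda-1=1/a$ and $\ell^2-\lambda=\lambda/(\mu a)$, we find
\begin{equation}\label{forms}
\zeta\,\Omega=\frac{\Lambda_1}{a\lambda}+i\,\frac{\Lambda_2}{a\ell},\qquad
\begin{aligned}
\Lambda_1&=X\,df+Y\,d\phi-a\nu,\\
\Lambda_2&=\mu^{-1}X\,d\phi-Y\,df+ae .
\end{aligned}
\end{equation}
System \eqref{CR} then gives
\[
\Lambda_1(\nu)+\Lambda_2(e)=Xg/\mu,\qquad \Lambda_1(e)-\mu\Lambda_2(\nu)=Yg .
\]
Therefore $|\Lambda_2|\le C|\Lambda_1|+C|x||g|$, and
\[
\Lambda_2\wedge\Lambda_1=\Lambda_1(\nu)^2+\frac1\mu\Lambda_1(e)^2-\frac g\mu\Lambda_1(x)
\ge c\big(|\Lambda_1|^2+|\Lambda_2|^2\big)-C|x|^2g^2 .
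\]
The left side equals $a^2\lambda\ell\,|\zeta|^2\,\omega\wedge dP$. We arrive at the basic inequality
\begin{equation}\label{basic}
|\Omega|^2\le C\,\omega\wedge dP+Cg^2\qquad\text{in }\mathcal O .
\end{equation}
All constants so far are uniform for $a\in[\theta/2,\bar a]$.

\medskip
\noindent{\bf A maximum principle.} Let $a<a_*$. There are arbitrarily small $r$ such that $P<0$ on $\partial B_r$. Fix one of them and let $E_h=\{r<|x|<1,\ P>h\}$, where $h>h_0:=\max\{0,\max_{\partial B_1}P\}$. On this annulus $(P-h)_+$ is Lipschitz, with compact support contained in $\mathcal O$. Since $\omega$ is closed, Stokes' theorem gives $\int_{E_h}\omega\wedge dP=0$. By \eqref{basic} and \eqref{Pg},
\[
\int_{E_h}|\nabla P|^2\le C\int_{E_h}|x|^{2\delta-2}\le C|E_h|^\delta .
\]
The Sobolev inequality $\|w\|_2\le C\|\nabla w\|_1$ now yields, for $h'>h$,
\[
(h'-h)^2|E_{h'}|\le C\Big(\int_{E_h}|\nabla P|\Big)^2\le C|E_h|^{1+\delta}.
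\]
By Stampacchia's iteration, $P\le h_0+C$ on the annulus, with $C$ independent of $r$ and $a$. Letting $r\to0$ and then $a\uparrow\min\{a_*,\bar a\}$ proves the first assertion of the proposition.

\medskip
\noindent{\bf The admissible exponents.} Suppose that $a_*<\bar a$ and take $a=a_*$. We have just shown that $P\le C$. Consider a circle $\partial B_r\subset\mathcal O$ on which $\nabla v$ has degree $-j$, with $j\in\mathbb Z$. On it, $\zeta$ has the same degree as $X-iY=(x_1-ix_2)\exp(i\phi)$, namely $-1-j$. Hence
\begin{equation}\label{period}
\oint_{\partial B_r}\omega=2\pi\big(1-(\ell-1)j\big).
\end{equation}
Assume that $\ell\ne2$ and $\ell\ne3/2$. Since $\ell>4/3$, the numbers \eqref{period} are bounded away from zero.

Let $\Phi$ be a nondecreasing locally Lipschitz function that vanishes near $-\infty$, and let $\eta\ge0$ be a Lipschitz cutoff in $B_1\setminus\{0\}$. From \eqref{basic} and $\int\omega\wedge d(\eta^2\Phi(P))=0$ we get
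\begin{equation}\label{cacc}
\int\eta^2\Phi'(P)|\Omega|^2\le C\int\eta|\nabla\eta|\,\Phi(P)|\Omega|+C\int\eta^2\Phi'(P)g^2 .
\end{equation}
Take $T$ large, $0<\sigma<\delta$ and $\Phi(P)=(P+\sigma T)_+$. Let $\eta$ be the piecewise linear function of $\log(1/|x|)$ that equals $1$ on $[2T,3T]$ and vanishes outside $[T,4T]$. Then $\int|\nabla\eta|^2=4\pi/T$. Using Young's inequality and \eqref{Pg},
\begin{equation}\label{upper}
\int_{\{P>-\sigma T\}}\eta^2|\Omega|^2\le C\,\frac{(1+\sigma T)^2}T+C\exp\big(2(\sigma-\delta)T\big)\le C\sigma^2T+C .
\end{equation}

Suppose that a circle $\partial B_r$ contains a point where $P\ge1-\sigma T$. Then either the whole circle lies in $\{P>-\sigma T\}$, and \eqref{period} applies, or $P$ drops by $1$ along an arc contained in that set. In both cases the integral of $|\Omega|$ over $\partial B_r\cap\{P>-\sigma T\}$ is at least some $c>0$ that does not depend on $r,\sigma,T$. By the Cauchy--Schwarz inequality, the integral of $|\Omega|^2$ over that set is at least $c^2/(2\pi r)$.

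If this happened for all $r$ with $2T\le\log(1/r)\le3T$, the left side of \eqref{upper} would be at least $c^2T/(2\pi)$. That is impossible if $\sigma$ is fixed small and $T$ is large. So for every large $T$ there is such an $r$ with
\[
\max_{\partial B_r}P<1-\sigma T\le1+\tfrac\sigma3\log r .
\]
It follows that $S(r)\le Cr^{a_*(1+\sigma/3)}$ along a sequence $r\to0$, which contradicts the definition of $a_*$. Thus $\ell(a_*)$ is $2$ or $3/2$. In all cases $\min\{a_*,\bar a\}\ge\alpha$, which proves \eqref{decay}. \qed

\section{Regularity}\label{reg}

We prove Theorems \ref{main} and \ref{alldim} together. Assume that
\[
0<a<\alpha_n,\qquad\text{or else}\qquad n=2\ \text{ and }\ a=\alpha .
\]
In both cases $a<1/\mu$, so Lemma \ref{scale} is available. We fix a time $|t|<1$ and omit it from the notation. For $x\in B_{3/2}$ with $\rho(x)>0$, let $r(x)$ be the largest $r\le r_0$ such that
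\[
|\nabla u(y)-\nabla u(x)|\le\rho(x)/2\qquad\text{for }|y-x|\le r,
\]
and put $N(x)=\rho(x)^{1/a}/r(x)$. By \eqref{F1}, $N$ is bounded on every set $\{\rho\ge c\}$, $c>0$.

\medskip
\noindent{\bf A uniform bound for $N$.} We claim that $N\le C$ in $B_1\cap\{\rho>0\}$. If not, there are solutions $u_i$ bounded by $M$, times $|t_i|<1$ and points of $B_1$ where $N=L_i^2\to\infty$.

We first improve these points by a doubling argument, as in \cite{PQS}. Replace the current point $x$ by a point $y$ such that
\[
|y-x|\le L_i\,r(x),\qquad\rho(y)\ge\rho(x),\qquad N(y)\ge2N(x),
\]
and repeat as long as this is possible. Since $r\le G^{1/a}/N$, the total displacement is at most $2G^{1/a}/L_i$, which tends to zero. Since $\rho$ does not decrease, the process stops at some point $x_i$. Put $R_i=\rho(x_i)$ and $r_i=r(x_i)$. Then
\begin{equation}\label{blow}
R_i^{1/a}/r_i\to\infty,
\end{equation}
so $r_i\to0$ and \eqref{range} holds for large $i$. Moreover,
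\[
r(z)\ge\tfrac12r_i\big(\rho(z)/R_i\big)^{1/a}\qquad\text{if }|z-x_i|\le L_ir_i\ \text{ and }\ \rho(z)\ge R_i .
\]
Let $|x-x_i|\le L_ir_i$ and $\rho(x)>2R_i$. Choose $z$ on the segment from $x_i$ to $x$ with $\rho(z)=\rho(x)/2$. Then $|\nabla u_i(x)-\nabla u_i(z)|\ge\rho(z)$, so $|x-x_i|\ge|x-z|\ge r(z)$. For the rescaled solutions this means that
\[
|\nabla\tilde u_i(y,0)|\le2\max\{1,2|y|\}^a\qquad\text{for }|y|\le L_i .
\]
Lemma \ref{scale}(ii) gives a limit $U$, which is $p$-harmonic in $\RR^n$ and satisfies the same bound. Since $r_i<r_0$, the definition of $r(x_i)$ implies that $\max_{|y|\le1}|\nabla U(y)-\nabla U(0)|=1/2$. So $U$ is not affine. If $a<\alpha_n$, this is a contradiction.

Now let $n=2$ and $a=\alpha$. The complex gradient of $U$ is quasiregular \cite{Ma}. By the Stoilow factorization it equals $H\circ\chi$, where $H$ is entire and $\chi$ is a quasiconformal homeomorphism of the plane. The map $\chi^{-1}$ has polynomial growth \cite{AIM}. Hence $H$ is a nonconstant polynomial, and $\nabla U$ has an isolated zero of nonzero degree.

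Such a zero persists under uniform approximation. So for large $i$ the function $u_i(\cdot,t_i)$ has a critical point $z_i$ with $|z_i-x_i|\le C_1r_i$, where $C_1$ does not depend on $i$. By \eqref{F1} and \eqref{ut}, the functions $v(x)=u_i(z_i+x/4,t_i)$ satisfy \eqref{hyp} with a fixed $\eps<1/\alpha-\mu$ and a fixed $K$. Then \eqref{decay} gives $R_i\le C(C_1r_i)^\alpha$, which contradicts \eqref{blow}. The claim is proved.

\medskip
\noindent{\bf The estimates.} By the claim, Lemma \ref{scale}(i) applies at every noncritical point of $Q_1$, with $R=\rho$ and $r=c\rho^{1/a}$. Scaling back gives
\[
|D^ju|\le C_jRr^{1-j}\le C_j'\,\rho^{1-(j-1)/a},
\]
which is \eqref{point}.

Put $\beta=\rho^{1/a}$ and write $1+a=k+\gamma$, with $k$ an integer and $0<\gamma\le1$. The case $j=2$ shows that $|\nabla\beta|\le C$ where $\beta>0$. As $\beta$ is continuous, it is Lipschitz in $B_1$, with some uniform constant $C_0$. The estimates now read
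\[
|D^ju|\le C_j'\,\beta^{k+\gamma-j}\qquad\text{where }\beta>0 .
\]
Let $1\le j<k$, and suppose that $D^ju$ is continuous and vanishes on the critical set; this is true for $j=1$. At a critical point $x_0$ we then have $D^ju(x)=O(|x-x_0|^{1+\gamma})$. So $D^{j+1}u(x_0)$ exists and is zero, and $D^{j+1}u$ is continuous. By induction, $u(\cdot,t)\in C^k(B_1)$ and $|D^ku|\le C\beta^\gamma$.

Take $x,y\in B_1$. If $2C_0|x-y|\ge\beta(x)$, then $\beta(x)$ and $\beta(y)$ are at most $3C_0|x-y|$, and so $|D^ku(x)-D^ku(y)|\le C|x-y|^\gamma$. Otherwise $\beta\ge\beta(x)/2$ on the segment from $x$ to $y$, and the bound for $D^{k+1}u$ gives
\[
|D^ku(x)-D^ku(y)|\le C\beta(x)^{\gamma-1}|x-y|\le C|x-y|^\gamma .
\]
This proves \eqref{holder}. Interpolating between \eqref{holder} and Proposition \ref{almost} shows that, for $j\le k$, $D^ju$ is H\"older continuous in time with every exponent less than $1-j/(1+a)$.

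\medskip
\noindent{\bf Optimality.} Let $U$ be a non-affine $p$-harmonic function in $\RR^n$ with $|\nabla U|\le C(1+|x|)^{a'}$. The functions $L^{-1-a'}U(Lx)$, $L\ge1$, are stationary solutions, uniformly bounded in $Q_4$. If \eqref{point} held with an exponent $a>a'$, then at each noncritical point we would have, for large $L$,
\[
|D^2U|\le C|\nabla U|^{1-1/a}L^{a'/a-1}\longrightarrow0,
\]
and $U$ would be affine. So \eqref{point} fails for $a>\alpha_n$. In the plane we conclude that $\alpha_2=\alpha$. The class in \eqref{holder} is optimal even for stationary solutions, by the examples in \cite{IM}.

\medskip
\noindent{\bf Dimensions three and four.} In the ranges listed in Theorem \ref{alldim}, $p$-harmonic functions satisfy a uniform interior $C^{2,\sigma}$ estimate for some $\sigma=\sigma(n,p)>0$; see \cite[Theorems 1.2 and 4.9]{BDN}. By scaling, an entire $p$-harmonic function with $|\nabla U|\le C(1+|x|)^a$, $a<1+\sigma$, has constant Hessian $B$.

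Suppose that $B$ has an eigenvalue $b\ne0$. In the equation $\operatorname{tr}B=(2-p)B\nu\cdot\nu$, where $\nu=\nabla U/|\nabla U|$, let $x\to\infty$ along a corresponding eigenvector. We get $\operatorname{tr}B=(2-p)b$. So all nonzero eigenvalues are equal and their number is $2-p\in(0,1)$, which is absurd. Hence $U$ is affine and $\alpha_n\ge1+\sigma$. We may therefore take $a>1$, and both theorems are proved. \qed

\section{Application. Selfsimilar behaviour at critical points}\label{app}

Let $n=2$. Besides $\alpha$, Proposition \ref{schwarz} singles out the exponent
\[
\hat\alpha=\frac{2p+2\sqrt{p^2+5(p-1)}}{5(p-1)},
\]
for which $\ell(\hat\alpha)=3/2$. By \eqref{ell}, $\hat\alpha<1/\mu$ if and only if $p<9/8$. We show that these two exponents describe all critical points of order lower than that of the radial solution.

\begin{theorem}\label{crit}
Let $u$ be a planar weak solution of \eqref{ple} and let $\nabla u(x_0,t_0)=0$. Then exactly one of the following holds.

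\noindent{\rm(i)} For $a=\alpha$, or for $a=\hat\alpha$ and $p<9/8$, the limit
\[
U(y)=\lim_{r\to0}\,r^{-1-a}\big(u(x_0+ry,t_0)-u(x_0,t_0)\big)
\]
exists in $C^1_{\rm loc}(\RR^2)$ and is a nonzero $p$-harmonic function, homogeneous of degree $1+a$. The critical point $x_0$ of $u(\cdot,t_0)$ is isolated, with index $-1$ or $-2$ respectively.

\noindent{\rm(ii)} $|\nabla u(x,t_0)|=O(|x-x_0|^a)$ for every $a<1/(p-1)$.
\end{theorem}

\begin{proof}
After a translation and a scaling, Section \ref{plane} applies to $v=u(\cdot,t_0)$ with every $\bar a\in[\alpha,1/\mu)$, because $\eps$ is arbitrary in \eqref{ut}. If $a_*\ge1/\mu$ we obtain (ii).

Otherwise take $a=a_*<\bar a$. Then $\ell$ is $2$ or $3/2$, and $P\le C$. The function $w=W^2$ is single valued and bounded. Extended by zero at the critical points, it is continuous in $B_1\setminus\{0\}$. By \eqref{Pg}, $|w||g|\le C|x|^{\delta-1}$.

Apply \eqref{cacc} with $\Phi(P)=(\exp(4P)-\sigma)_+$ and let $\sigma\to0$. Since $dw=2w\Omega$, we get
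\[
\int_{\mathcal O}\eta^2|Dw|^2\le C\int|\nabla\eta|^2+C.
\]
A point has zero capacity in the plane, so $w\in W^{1,2}(B_{1/2})$. Inequality \eqref{basic} becomes
\[
|Dw|^2\le-C\det Dw+C|x|^{2\delta-2}.
\]

We now use Morrey's argument \cite{Mo}. The integral of $\det Dw$ over a disc of radius $r$ is bounded in absolute value by $r$ times the integral of $|Dw|^2$ over its boundary. Hence the energy $E(r)$ of $w$ in any disc $B_r(y)\subset B_{1/2}$ satisfies $E\le CrE'+Cr^{2\delta}$. It follows that $E(r)\le Cr^{2\tau}$ for some $\tau>0$, uniformly for $y\in B_{1/4}$, and so $w\in C^\tau(B_{1/4})$.

If $w(0)=0$, then $\rho\le C|x|^{a(1+\tau/2)}$, which contradicts the definition of $a_*$. So $w(0)\ne0$. Near the origin we therefore have
\[
\rho\simeq|x|^a,\qquad \int_{B_r}|\Omega|^2\le Cr^{2\tau}.
\]
Thus the critical point is isolated. The period \eqref{period} must vanish, since otherwise $|\Omega|^2$ would not be integrable. This gives the index $-1/(\ell-1)$.

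Evaluating the forms \eqref{forms} on the vector $x$ gives
\[
\Lambda_1(x)=X\big(df(x)-a\big)+Y\,d\phi(x),\qquad
\Lambda_2(x)=\mu^{-1}X\,d\phi(x)-Y\big(df(x)-a\big).
\]
This linear system has determinant $X^2/\mu+Y^2\ge|x|^2$. Therefore $|df(x)-a|+|d\phi(x)|\le C|x||\Omega|$, and for $|y|=1$ and small $r$,
\[
\big|\partial_r\big(r^{-a}\nabla v(ry)\big)\big|\le C|\Omega(ry)| .
\]
By the energy decay, $|\Omega|/|x|$ is integrable near the origin. So $r^{-a}\nabla v(r\,\cdot)$ converges in $L^1(\partial B_1)$ as $r\to0$, and the limit is not zero. Lemma \ref{scale}(ii), applied with $R=r^a$, turns this into convergence in $C^1_{\rm loc}$ and shows that the limit $U$ is $p$-harmonic. It is homogeneous because the full limit exists.
\end{proof}

\end{document}
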